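\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb, bm, enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\def\eps{\varepsilon}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cP{\mathcal P}
\def\cU{\mathcal U}
\DeclareMathOperator{\val}{val}

\title{Graphs with uncomputable Ramsey--Tur\'an density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ramsey--Tur\'an density $\varrho_p(H)$ is the largest limiting edge density of $H$-free graphs in which every vertex subset of linear size contains a $K_p$. We show that for every sufficiently large $p$ there is a graph $H$ for which $\varrho_p(H)$ is not a computable real number. In particular, Ramsey--Tur\'an densities can be transcendental, and no effective analogue of the Erd\H{o}s--Stone--Simonovits theorem holds for them, even approximately. The main ingredient is a new construction of Bollob\'as--Erd\H{o}s type graphs, in which rotations of a sphere are replaced by arbitrary permutations. We combine it with the theorem $\mathsf{MIP}^*=\mathsf{RE}$ and a tiling argument.
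\end{abstract}

\section{Introduction}
\emph{Ramsey--Tur\'an theory} asks how dense an $H$-free graph can be if it has no large sparse subset. Let $\alpha_p(G)$ be the largest size of a $K_p$-free vertex subset of $G$, and let $\mathsf{RT}_p(n,H,m)$ be the maximum number of edges in an $n$-vertex $H$-free graph $G$ with $\alpha_p(G)\le m$. The \emph{Ramsey--Tur\'an density} of $H$ is
\[
\varrho_p(H):=\lim_{\eps\to0}\limsup_{n\to\infty}\mathsf{RT}_p(n,H,\eps n)\Big/\binom n2 .
\]
Without the condition on $\alpha_p$, the Erd\H{o}s--Stone--Simonovits theorem gives the density in terms of the chromatic number of $H$. The search for a counterpart of this theorem goes back to Erd\H{o}s, Hajnal, S\'os and Szemer\'edi~\cite{EHSS}, who completed the determination of $\varrho_2(K_q)$ and bounded $\varrho_2(H)$ by a variant of arboricity. Together with Simonovits, they gave a procedure which finds simple extremal structures for multicolored cliques~\cite{EHSSS93}, and developed the theory for general $p$~\cite{EHSSS94}. More recently, Gao, Jiang, Liu and Sankar~\cite{GJLS} reduced the clique counting version to a bounded optimization problem. See~\cite{SS} for a survey.

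In this paper, we show that no such reduction exists for general $p$ and $H$. A real number is \emph{computable} if some algorithm, on input $k$, outputs a rational number within $1/k$ of it.

\begin{theorem}\label{thm:main}
For every sufficiently large $p$, there is a graph $H$ such that $\varrho_p(H)$ is not computable. In particular, $\varrho_p(H)$ is transcendental.
\end{theorem}

The density in Theorem~\ref{thm:main} can be approached from below by a computer search. Hence, for any sound system of machine-checkable proofs, such as the regularity method combined with flag algebras, there is a rational $c>\varrho_p(H)$ for which the system cannot prove $\varrho_p(H)\le c$. Our $p$ is very large, and we make no claim about $p=2$ or about cliques.

Several extremal problems are known to be undecidable. Hatami and Norin~\cite{HN} proved this for inequalities between homomorphism densities, and Li and Liu~\cite{LL} for comparing hypergraph Tur\'an densities. These results concern exact comparison. The Tur\'an density of a finite family of hypergraphs can be transcendental, but it is always a computable number (see~\cite{LL}). Closer in spirit to Theorem~\ref{thm:main} is the disproof of the Aldous--Lyons conjecture~\cite{BCLV,BCV}, which shows that no single algorithm approximates the values of all subgroup tests.

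Our starting point is a limitation of dependent random choice. Extending an example of Kostochka and Sudakov~\cite{KS}, Im, Jiang, Liu and Tran~\cite{IJLT} constructed graphs of density $\ell/p$ in which every set of linear size contains $p$ vertices, no $\ell+1$ of which have linearly many common neighbors. To obtain Ramsey--Tur\'an graphs, one turns these $p$-tuples into cliques, and must then keep the cliques out of each other's small common neighborhoods. This was done for density $1/2$ by Bollob\'as and Erd\H{o}s~\cite{BE}, for powers of $1/2$ by Balogh and Lenz~\cite{BL}, and for $\ell/p\le1/2$ by Liu, Reiher, Sharifzadeh and Staden~\cite{LRSS}. We do it for nearly arbitrary patterns of common neighborhoods.

A \emph{complex} on $[p]$ is a family of subsets of $[p]$, called \emph{faces}, which contains all singletons and is closed under taking subsets. Given complexes $\cA,\cB$ on $[p]$, a \emph{template} consists of finite sets $A,B$, permutations $\sigma_1,\dots,\sigma_p$ of $A$ and $\tau_1,\dots,\tau_p$ of $B$, and a set $E\subseteq A\times B$ such that for all $(a,b)\in A\times B$,
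\[
\{j:(\sigma_ja,b)\in E\}\in\cA\qquad\text{and}\qquad\{j:(a,\tau_jb)\in E\}\in\cB .
\]
Let $d(\cA,\cB)$ be the supremum of the \emph{density} $|E|/(|A||B|)$ over all templates.

\begin{theorem}\label{thm:construction}
Let $\cA,\cB$ be complexes on $[p]$ with no face of size $p-1$, and let $r\ge2$ and $\eps>0$. For all sufficiently large $n$, there is an $n$-vertex graph $G$ with $\alpha_p(G)\le\eps n$ and an equipartition $V_1\cup\dots\cup V_r$ such that the following hold.
\begin{itemize}
\item[(i)] The density between any two parts is at least $d(\cA,\cB)-\eps$.
\item[(ii)] Each $G[V_i]$ is $K_{p+1}$-free and $K_{2,p}$-free.
\item[(iii)] The vertices of each $K_p$ in $V_i$ can be ordered as $v_1,\dots,v_p$ so that, whenever $\{v_j:j\in N\}$ is completely joined to a $K_p$ in $V_{i'}$, we have $N\in\cA$ if $i<i'$, and $N\in\cB$ if $i>i'$.
\end{itemize}
\end{theorem}

For example, if both complexes consist of all sets of size at most $\ell$, then translations of $\Z_p$ show that $d(\cA,\cB)=\ell/p$. Taking $r$ large, we recover the result of~\cite{IJLT} for $\ell\le p-2$. The next result says that for dense templates our construction is extremal for a single forbidden graph.

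\begin{theorem}\label{thm:transfer}
Let $\cA,\cB$ be complexes on $[p]$ with no face of size $p-1$ and with $d(\cA,\cB)\ge8/9$. Then there is a graph $H$ with $\varrho_p(H)=\frac34d(\cA,\cB)$.
\end{theorem}

Theorem~\ref{thm:main} is an immediate consequence of Theorem~\ref{thm:transfer} and the following.

\begin{theorem}\label{thm:template}
For every sufficiently large $p$, there are complexes $\cA,\cB$ on $[p]$ with no face of size $p-1$ such that $d(\cA,\cB)$ is at least $8/9$ and is not computable.
\end{theorem}

\paragraph{Proof sketch.}
The geometric constructions rely on convexity, which a general template lacks. In Theorem~\ref{thm:construction}, vertices are instead long sparse strings, and two strings consult the template at the first coordinate occupied in both. The cliques are sunflowers: $p$ permuted copies of one string, each with a few extra coordinates. A martingale argument finds a sunflower in every dense set, with enough freedom that the petals of one sunflower meet at most one petal of a sunflower from another part. This takes the place of convexity. For Theorem~\ref{thm:transfer}, we extract a template from a regular pair, and merge all forbidden patterns into one graph by means of an odd cycle. For Theorem~\ref{thm:template}, we view a template as an action of a product of two free groups. Functions on a product of two complex spheres allow such actions to simulate quantum strategies. We then run all Turing machines at once, at geometrically decreasing densities.

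\paragraph{Organization.}
Section~\ref{sec:prelim} lists the tools we need. Theorems~\ref{thm:construction}, \ref{thm:transfer} and~\ref{thm:template} are proved in Sections~\ref{sec:construction}, \ref{sec:transfer} and~\ref{sec:template}, respectively.

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$ and $\Z_q=\Z/q\Z$, and $F_k$ for the free group on $k$ generators. A permutation of $A$ or of $B$ acts on $A\times B$ through the corresponding coordinate. Inner products are linear in the first argument. In a hierarchy $x\ll y\ll\cdots$, each constant is small enough in terms of all those to its right.

\section{Preliminaries}\label{sec:prelim}

A \emph{measurement} on a finite dimensional complex inner product space is a tuple of positive semidefinite operators summing to the identity. A \emph{game} is an array of nonnegative rationals $c_{xyab}$, with $x,y\in\Z_q$ and $a,b\in\Z_m$. Its \emph{quantum value} is the supremum of
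\[
\sum_{x,y,a,b}c_{xyab}\langle(P^x_a\otimes Q^y_b)\psi,\psi\rangle
\]
over all finite dimensional spaces $\cH,\cH'$, unit vectors $\psi\in\cH\otimes\cH'$, and measurements $(P^x_a)_a$ on $\cH$ and $(Q^y_b)_b$ on $\cH'$. By Naimark's dilation theorem, the supremum is unchanged if all the operators are required to be projections. We use $\mathsf{MIP}^*=\mathsf{RE}$, due to Ji, Natarajan, Vidick, Wright and Yuen, in the following form.

\begin{theorem}[\cite{JNVWY}]\label{thm:mip}
From a Turing machine one can compute a game whose quantum value is $1$ if the machine halts, and at most $1/2$ otherwise.
\end{theorem}

We also need two standard random constructions. The first is essentially due to Erd\H{o}s and Hajnal~\cite{EH}.

\begin{lemma}\label{lem:girth}
Let $1/n\ll c,1/p$. There is a family of ordered $p$-tuples of distinct elements of $[n]$ which has no Berge cycle of length at most $4$, and which meets $U_1\times\dots\times U_p$ for all $U_1,\dots,U_p\subseteq[n]$ of size at least $cn$.
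\end{lemma}
\begin{proof}
Select each tuple with probability $n^{1-p}\log n$. By Chernoff's bound, with high probability each of the at most $2^{pn}$ products contains at least $n$ selected tuples. The expected number of short cycles is $O(\log^4n)$. Delete a tuple from each.
\end{proof}

\begin{lemma}\label{lem:quasi}
Fix $r$ and $0<\theta\le1/r$, and let $b=\Theta(L^{1/3})$ with $L$ large. There are edge-disjoint graphs $\Gamma_1,\dots,\Gamma_r$ on $[L]$ such that for all $i\in[r]$ and all $U,U'\subseteq[L]$ of size at most $b$, the number of pairs in $U\times U'$ forming an edge of $\Gamma_i$ is $\theta|U||U'|\pm b^{7/4}$.
\end{lemma}
\begin{proof}
Put each pair independently into at most one graph, choosing each graph with probability $\theta$. There are $e^{O(b\log L)}$ conditions, and by Hoeffding's inequality each fails with probability $e^{-\Omega(b^{3/2})}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:construction}}\label{sec:construction}

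\paragraph{Construction 1.}
Fix a template $(A,B,E)$ of density at least $d(\cA,\cB)-\eps/2$. Let
\[
1/n\ll1/L\ll\theta\ll1/k\ll\eps,\ 1/p,\ 1/r,\ 1/(|A||B|),
\]
and set
\[
m:=k|A||B|,\qquad\nu:=L^{-1/3},\qquad\gamma:=\frac{\eps^2}{300pm},\qquad b:=\Big\lceil\frac{2pm}{\gamma^2\nu}\Big\rceil .
\]
Let $\Gamma_1,\dots,\Gamma_r$ be given by Lemma~\ref{lem:quasi}.

The set of \emph{states} is $\Omega:=\{*\}\cup((A\times B)\times[k])$, and the \emph{level} of a state $(u,h)$ is $h$. Give $*$ probability $1-\nu$ and every other state probability $\nu/m$, and let $\mu$ be the product measure on the set $\Omega^L$ of \emph{strings}. Two states are \emph{close} if they are equal, or are of the form $(u,h),(u,h+1)$, or are of the form $*,(u,1)$. Two strings are close if they are close in every coordinate. For $j\in[p]$, let $\rho_j$ fix $*$ and send $(u,h)$ to $(\sigma_j\tau_ju,h)$. Applied coordinatewise, $\rho_j$ preserves $\mu$ and closeness.

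A tuple of strings $(\bm x_1,\dots,\bm x_p)$ is an \emph{$i$-sunflower} if there are a string $\bm z$ and possibly empty \emph{petals} $P_1,\dots,P_p\subseteq[L]$ such that
\begin{itemize}
\item[(S1)] $\bm x_j(t)$ is close to $\rho_j\bm z(t)$ whenever $t\notin P_j$;
\item[(S2)] for $j\ne j'$, every pair in $P_j\times P_{j'}$ forms an edge of $\Gamma_i$;
\item[(S3)] for $i'\neq i$, the set $P_1\cup\dots\cup P_p$ spans no edge of $\Gamma_{i'}$.
\end{itemize}

Assign strings to the vertices of each $V_i$ so that every string $\bm x$ is used $\mu(\bm x)|V_i|\pm1$ times. Apply Lemma~\ref{lem:girth} to $V_i$ with $c=\frac\eps3\min_{\bm x}\mu(\bm x)$, and place a $K_p$ on every tuple of the resulting family whose strings form an $i$-sunflower. This defines $G[V_i]$.

For strings $\bm x,\bm y$, let $t(\bm x,\bm y)$ be the first coordinate in which both differ from $*$. For $i<i'$, join a vertex of $V_i$ with string $\bm x$ to a vertex of $V_{i'}$ with string $\bm y$ if $t=t(\bm x,\bm y)$ exists, both $\bm x(t)$ and $\bm y(t)$ have level at least $3$, and the $A$-entry of $\bm x(t)$ and the $B$-entry of $\bm y(t)$ form a pair in $E$.

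\medskip

The bound on $\alpha_p(G)$ rests on Lemma~\ref{lem:sunflower} below.

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
For independent random strings, $t(\bm x,\bm y)$ exists with probability $1-(1-\nu^2)^L\to1$. Given its value, the two states there are independent and uniform in $\Omega\setminus\{*\}$. This gives (i). By the girth condition, two tuples share at most one vertex, and every triangle or $4$-cycle of $G[V_i]$ lies inside a tuple. This gives (ii), and shows that each $K_p$ in $V_i$ is one of the tuples. We order it accordingly.

For (iii), we treat $i<i'$, the other case being symmetric. Let $(\bm x_j)$ and $(\bm y_l)$ be the sunflowers of the two cliques, with petals $P_j$ and $P'_l$. Put $P=\bigcup_jP_j$ and $N'=\{l:P'_l\cap P=\varnothing\}$. By (S3) for $(\bm x_j)$ and (S2) for $(\bm y_l)$, we have $|N'|\ge p-1$. We may assume $N\ne\varnothing$. Choose $(j_0,l_0)\in N\times N'$ minimizing $t:=t(\bm x_{j_0},\bm y_{l_0})$.

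Suppose first that $t\notin P$. As $\bm x_{j_0}(t)$ has level at least $3$, (S1) shows that $\bm z(t)$ has level at least $2$. Let $a$ be its $A$-entry. By (S1) again, every $\bm x_j(t)$ differs from $*$ and has $A$-entry $\sigma_ja$. By minimality, $t(\bm x_j,\bm y_{l_0})=t$ for all $j\in N$. Hence $(\sigma_ja,b_0)\in E$ for all $j\in N$, where $b_0$ is the $B$-entry of $\bm y_{l_0}(t)$. So $N\in\cA$. If instead $t\in P$, then $t\notin P'_l$ for all $l\in N'$. The same argument with the two sunflowers exchanged gives $N'\in\cB$, which is impossible since $|N'|\ge p-1$.

Finally, let $U$ be a set of at least $\eps n$ vertices, and choose $i$ with $|U\cap V_i|\ge\eps|V_i|$. Let $\cU$ be the set of strings for which at least an $\eps/2$ fraction of their vertices in $V_i$ lie in $U$. Then $\mu(\cU)\ge\eps/3$, so $\cU$ contains an $i$-sunflower by Lemma~\ref{lem:sunflower}. By the choice of the tuples, $U$ contains a $K_p$.
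\end{proof}

It remains to find sunflowers. We first enlarge a dense set slightly to make its total influence bounded. Write $\E_t$ for averaging over the $t$-th coordinate.

\begin{lemma}\label{lem:enlarge}
For every $\cU\subseteq\Omega^L$, there is $f:\Omega^L\to\{0,1\}$ such that $f=1$ on $\cU$, every string with $f=1$ is close to a string of $\cU$, and $\sum_t\E|f-\E_tf|\le2m$.
\end{lemma}
\begin{proof}
For $I\subseteq[L]$, let $\cU_I$ be the set of strings obtained from $\cU$ by replacing the states in the coordinates of $I$ by close ones. Let $\Delta_t(I)=\mu(\cU_{I\cup\{t\}})-\mu(\cU_{I\setminus\{t\}})$. If $I$ contains each coordinate independently with probability $s$, then $\frac{d}{ds}\E\mu(\cU_I)=\E\sum_t\Delta_t(I)$ by the Margulis--Russo formula. Integrating over $s\in[0,1]$, we find $I$ with $\sum_t\Delta_t(I)\le1$. Let $f$ be the indicator of $\cU_I$.

Fix all coordinates except $t$. If $f$ is not constant on this line, then $\cU_{I\setminus\{t\}}$ meets the line in a nonempty proper subset. Closeness defines a connected graph on $\Omega$, so $\cU_{I\cup\{t\}}$ contains a further point of the line, of probability at least $\nu/m$. The mean of $|f-\E_tf|$ on the line is at most $2\nu$. Thus $\E|f-\E_tf|\le2m\Delta_t(I)$.
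\end{proof}

The next lemma is in the spirit of Hatami's structure theorem for functions of small total influence~\cite{Hatami}, but has a short direct proof.

\begin{lemma}\label{lem:subcube}
Let $f_1,\dots,f_p:\Omega^L\to\{0,1\}$ satisfy $\E f_j\ge\eps/3$ and $\sum_t\E|f_j-\E_tf_j|\le2m$. Then one can fix the coordinates outside some set $D$ of size at most $b$ so that every $f_j$ has conditional mean at least $\eps/6$.
\end{lemma}
\begin{proof}
We go through the coordinates of a random string $\bm z$ in order, and either reveal or skip each one. Let $\cG_t$ be the information revealed in the first $t$ steps, and for $\omega\in\Omega$ let
\[
\phi_{j,t}(\omega):=\E[f_j\mid\cG_{t-1},\bm z(t)=\omega]-\E[f_j\mid\cG_{t-1}]=\E[f_j-\E_tf_j\mid\cG_{t-1},\bm z(t)=\omega].
\]
Put $t$ in $D_j$ if $\|\phi_{j,t}\|_\infty>\gamma$, and skip $t$ if it lies in $D:=\bigcup_jD_j$. This decision depends only on $\cG_{t-1}$. So the unrevealed coordinates remain independent, with their original distribution.

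The martingale $\E[f_j\mid\cG_t]$ has increments $\bm 1_{t\notin D}\,\phi_{j,t}(\bm z(t))$, which are at most $\gamma$ in absolute value. Its final variance is therefore at most $\gamma\sum_t\E|f_j-\E_tf_j|\le2m\gamma$. By Chebyshev's inequality, $\E[f_j\mid\cG_L]<\eps/6$ has probability at most $72m\gamma/\eps^2<1/(4p)$.

To bound $|D|$, let $X=\sum_{t\in D_j}\phi_{j,t}(\bm z(t))/\|\phi_{j,t}\|_2$. Each term has mean zero given $\bm z(1),\dots,\bm z(t-1)$, so $\E X^2=\E|D_j|$. By the Cauchy--Schwarz inequality,
\[
\sqrt{\E|D_j|}\ge\E[f_jX]=\E\sum_{t\in D_j}\|\phi_{j,t}\|_2\ge\gamma\sqrt{\nu/m}\;\E|D_j| .
\]
Hence $\E|D|\le pm/(\gamma^2\nu)\le b/2$. By Markov's inequality, some outcome has $|D|\le b$ and $\E[f_j\mid\cG_L]\ge\eps/6$ for all $j$.
\end{proof}

\begin{lemma}\label{lem:sunflower}
For each $i\in[r]$, every $\cU\subseteq\Omega^L$ with $\mu(\cU)\ge\eps/3$ contains an $i$-sunflower.
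\end{lemma}
\begin{proof}
Let $f_j$ be given by Lemma~\ref{lem:enlarge} for $\rho_j^{-1}\cU$, and apply Lemma~\ref{lem:subcube}. Let $\bm z$ take the fixed values outside $D$ and the value $*$ on $D$. Call $P\subseteq D$ \emph{$j$-feasible} if some string with $f_j=1$ agrees with $\bm z$ outside $P$. In this case some $\bm x_j\in\cU$ satisfies (S1) with $P_j=P$. So it suffices to choose feasible sets satisfying (S2) and (S3).

Let $K=\lceil12\nu b/\eps\rceil$, which is bounded independently of $L$ and $\theta$. A random string has more than $K$ states other than $*$ on $D$ with probability at most $\eps/12$. Hence, for some $k_j\le K$, there are at least $\frac{\eps}{12(K+1)}\nu^{-k_j}$ sets of size $k_j$ that are $j$-feasible. Take $D'\supseteq D$ of size $b$. Ordering these sets, we get a subset of $(D')^{k_j}$ of density at least $2c$, where $c>0$ is independent of $L$ and $\theta$. The tuples containing an edge of $\Gamma_1\cup\dots\cup\Gamma_r$ have density at most $2K^2r\theta\le c$. Discard them, and call the remaining family $\cP_j$.

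Now choose $P_j\in(D')^{k_j}$ independently and uniformly, and consider
\[
\E\prod_j\bm 1_{P_j\in\cP_j}\prod_{j<j'}\ \prod_{t\in P_j,\,t'\in P_{j'}}\bm 1_{tt'\in\Gamma_i}.
\]
We replace the factors $\bm 1_{tt'\in\Gamma_i}$ by $\theta$ one at a time. When all entries other than $t$ and $t'$ are fixed, every other factor depends on at most one of $t,t'$. So by Lemma~\ref{lem:quasi}, each replacement changes the expectation by at most $b^{-1/4}$. The expectation is thus at least $c^p\theta^{p^2K^2}-p^2K^2b^{-1/4}>0$. Any outcome with a nonzero product satisfies (S2) and (S3).
\end{proof}

\section{Proof of Theorem~\ref{thm:transfer}}\label{sec:transfer}

Write $d=d(\cA,\cB)$. Call a pair of complexes $(\cA',\cB')$ on $[p]$ \emph{admissible} if, after relabeling each of them and possibly exchanging the two, $\cA'\subseteq\cA$ and $\cB'\subseteq\cB$. Admissible pairs satisfy $d(\cA',\cB')\le d$.

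\paragraph{Construction 2.}
List the inadmissible pairs as $(\cA_i,\cB_i)$, $i\in[m]$, with repetitions so that $m\ge3$ is odd. Start with a clique $c_1c_2c_3c_4$, a cycle $u_1\dots u_m$, and vertices $s_1,\dots,s_m$. Join each $s_i$ to $c_1,c_2,u_i$, and each $u_i$ to $c_4$. We call this graph the \emph{skeleton}. Blow up each of its vertices to an independent class of size $4p$, denoted by the same letter.

To \emph{attach a bunch} to a vertex set is to add four new disjoint copies of $K_p$, completely joined to that set. For each $i\in[m]$, add two new copies $S_i,T_i$ of $K_p$, each labeled by $[p]$, and attach a bunch to each of the following sets:
\begin{itemize}
\item $\{v\}\cup c_1\cup c_2\cup c_3$ and $\{v\}\cup c_1\cup c_2\cup s_i$, for every $v\in S_i\cup T_i$;
\item $N\cup c_1\cup c_3\cup c_4$, for every $N\subseteq S_i$ which is a face of $\cA_i$;
\item $N\cup c_2\cup c_3\cup c_4$, for every $N\subseteq T_i$ which is a face of $\cB_i$.
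\end{itemize}
The resulting graph is $H$.

\subsection{The lower bound}

\begin{proof}[Proof that $\varrho_p(H)\ge\frac34d$]
It suffices to show that the graph $G$ of Theorem~\ref{thm:construction} with $r=4$ is $H$-free. Suppose that $H\subseteq G$. Color each class of the skeleton by a part containing at least $p$ of its vertices. The parts are $K_{2,p}$-free, so the coloring is proper. Name the colors so that $c_j$ has color $j$. The odd cycle avoids color $4$, so some $u_i$ has color $3$, and then $s_i$ has color $4$.

Every bunch is joined to three classes of distinct colors, and has at most one vertex in each of these three parts. So one of its four cliques lies in the remaining part. As the parts are $K_{p+1}$-free, the set to which the bunch is attached avoids that part. Since singletons are faces, it follows that $S_i$ lies in the part of color $1$ and $T_i$ in the part of color $2$. Moreover, every face of $\cA_i$ is completely joined to a $K_p$ in the part of color $2$, and every face of $\cB_i$ to a $K_p$ in the part of color $1$. By Theorem~\ref{thm:construction}(iii), $(\cA_i,\cB_i)$ is admissible, a contradiction.
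\end{proof}

\subsection{The upper bound}

We begin with regularity and symmetrization, as is usual in this area~\cite{EHSS,EHSSS93,LRSS}.

\begin{proof}[Proof that $\varrho_p(H)\le\frac34d$]
Let $1/n\ll\eps\ll\delta'\ll\delta\ll\kappa\ll\xi\ll\eta,1/|H|$. Let $G$ be an $n$-vertex graph of density at least $\frac34d+4\eta$ with $\alpha_p(G)\le\eps n$. We show that $H\subseteq G$. Call a set \emph{large} if it has at least $2\eps n$ vertices. A large set contains a $K_p$ avoiding any $|H|$ given vertices, so all cliques below can be chosen disjoint.

Take a $\delta'$-regular partition of $G$ with at least $1/\delta'$ clusters. Let $d_{ij}$ be the density between clusters $i\ne j$ if this pair is regular of density at least $\eta$, and let $d_{ij}=0$ in all other cases. Let $\lambda$ be the maximum of $\sum_{i,j}d_{ij}w_iw_j$ over probability vectors $\bm w$. Then $\lambda\ge\frac34d+\eta\ge\frac23+\eta$. Take a maximizer of smallest support, say $[\ell]$. Shifting weight between two coordinates shows that $d_{ij}>0$ for distinct $i,j\in[\ell]$, and that $\sum_jd_{ij}w_j=\lambda$ for all $i\in[\ell]$.

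Let $d_{12}$ be the largest density within $[\ell]$. As $\lambda\le(1-1/\ell)d_{12}$, we have $\ell\ge4$ and $d_{12}\ge\lambda$, and
\begin{equation}\label{eq:four}
d_{12}\ge d+\eta\quad\text{if }\ell=4.
\end{equation}
We have $\sum_jw_j(d_{1j}+d_{2j})=2\lambda>1$, while $d_{1j}+d_{2j}\le1$ for $j=1,2$. So we may assume $d_{13}+d_{23}\ge2\lambda$, and then
\begin{equation}\label{eq:three}
d_{12}+d_{13}d_{23}\ge d_{12}+d_{13}+d_{23}-1\ge3\lambda-1\ge1+3\eta .
\end{equation}

By the usual greedy embedding, followed by deleting vertices of atypical degree, we find disjoint sets $Q_j,W_j$ in cluster $j$, for each $j\le\min\{\ell,5\}$, with $|Q_j|=|H|$ and $|W_j|\ge\sqrt\eps n$, such that for $j\ne j'$:
\begin{itemize}
\item $Q_j$ is completely joined to $Q_{j'}\cup W_{j'}$;
\item every vertex of $W_j$ has at least $(d_{jj'}-\delta)|W_{j'}|$ neighbors in $W_{j'}$;
\item subsets of $W_j$ and $W_{j'}$ of relative size at least $\delta$ span density at least $d_{jj'}-\delta$.
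\end{itemize}

\begin{claim}\label{cl:free}
There is a $K_p$ in $W_1\cup W_3$ with a large common neighborhood in $W_2$. The same holds with $W_1$ and $W_2$ exchanged.
\end{claim}
\begin{poc}
Take a $K_p$ in $W_3$. The expected fraction of its vertices adjacent to both members of a random pair from $W_1\times W_2$ is at least $d_{13}d_{23}-2\delta$. So with probability at least $\xi$, this fraction is at least $d_{13}d_{23}-2\xi$. Hence some subclique $K$ of size at least $(d_{13}d_{23}-2\xi)p$ has common neighborhoods $U_1\subseteq W_1$ and $U_2\subseteq W_2$ of relative size at least $2^{-p}\xi$. All but $\delta|W_1|$ vertices of $U_1$ have at least $(d_{12}-\delta)|U_2|$ neighbors in $U_2$. Take a $K_p$ among these. In the same way, it has a subclique $K'$ of size at least $(d_{12}-2\xi)p$ with a large common neighborhood in $U_2$. By \eqref{eq:three}, the clique $K\cup K'$ has at least $p$ vertices.
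\end{poc}

\begin{claim}\label{cl:confined}
If $\ell=4$, then for some $i\in[m]$ there are labeled copies $S\subseteq W_1$ and $T\subseteq W_2$ of $K_p$ such that every face of $\cA_i$ in $S$ has a large common neighborhood in $W_2$, and every face of $\cB_i$ in $T$ has a large common neighborhood in $W_1$.
\end{claim}
\begin{poc}
The \emph{profile} of a labeled $K_p$ in $W_1$ is the complex of its subsets with at least $\kappa|W_2|$ common neighbors in $W_2$. There are a complex $\cA'$ and a set $X\subseteq W_1$ of relative size at least $\xi^{2^{2^p}}$ such that every subset of $X$ of size at least $\xi|X|$ contains a clique of profile $\cA'$. Indeed, otherwise we could eliminate the profiles one by one and end with a large $K_p$-free set. Define $\cB'$ and $Y\subseteq W_2$ symmetrically. It suffices to show that $(\cA',\cB')$ is inadmissible. By \eqref{eq:four}, this follows from $d(\cA',\cB')\ge d_{12}-o(1)$, where $o(1)$ tends to $0$ with $\xi$.

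View the labeled cliques of profile $\cA'$ in $X$ as the edges of a $p$-partite hypergraph on $p$ copies of $X$. Let $g_1,\dots,g_p:X\to[0,1]$ be a fractional vertex cover. Partition $X$ into at most $2^p\xi^{-1/2}$ classes, on each of which every $g_j$ varies by at most $\xi^{1/(2p)}$. A class of size at least $\xi|X|$ contains an edge, so $\sum_jg_j(x)\ge1-o(1)$ for all $x$ in that class. Thus the cover has weight at least $(1-o(1))|X|$. By linear programming duality, there is a rational fractional matching of this weight. That is, for some integer $h$, there is a multiset of $(1-o(1))h|X|$ cliques of profile $\cA'$ which uses each vertex at most $h$ times in each position.

Let $A=X\times[h]$, and index these cliques by distinct elements $a\in A$. We can choose permutations $\sigma_j$ of $A$ such that $\sigma_ja$ is a copy of the $j$-th vertex of the clique with index $a$. Define $B$ and $\tau_j$ from $Y$ in the same way. The set $E\subseteq A\times B$ of pairs adjacent in $G$ has density at least $d_{12}-\delta$. The fraction of $u\in A\times B$ with $\{j:\sigma_ju\in E\}\notin\cA'$ is at most $o(1)+2^p\kappa|W_2|/|Y|=o(1)$. For each such $u$, delete $\sigma_1u,\dots,\sigma_pu$ from $E$, and do the same for $\cB'$. This leaves a template for $(\cA',\cB')$ of density at least $d_{12}-o(1)$.
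\end{poc}

We now color the skeleton properly, giving $c_j$ color $j$. If $\ell\ge5$, give $u_1$ color $5$. If $\ell=4$, take $i$ from Claim~\ref{cl:confined}, and give $u_i$ color $3$ and $s_i$ color $4$. In both cases, color the rest of the cycle alternately by $1$ and $2$, and all remaining $s_{i'}$ by $3$. Embed the classes of color $j$ in $Q_j$.

If $\ell=4$, embed $S_i,T_i$ by Claim~\ref{cl:confined}. Embed all other $S_{i'},T_{i'}$ by Claim~\ref{cl:free}. Each bunch is attached to three classes and a subset $N$ of one of these cliques. Let $j\in[4]$ be the color missing from the three classes. In every case $N$ has a large common neighborhood in $W_j$: by the two claims if $j\in\{1,2\}$, and by the degree condition if $j\in\{3,4\}$. Embedding the bunches in these neighborhoods completes a copy of $H$.
\end{proof}

\section{Proof of Theorem~\ref{thm:template}}\label{sec:template}

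A \emph{$k$-grid} is a finite set $A\times B$ of \emph{sites}, with permutations $\sigma_1,\dots,\sigma_k$ of $A$ and $\tau_1,\dots,\tau_k$ of $B$, called \emph{generators}. They define an action of $F_k\times F_k$. A \emph{rule} is a function $\Phi:\Sigma^S\to\mathbb Q$, where $\Sigma$ is a finite alphabet and $S\subseteq F_k\times F_k$ is finite. The \emph{score} of a labeling $\omega:A\times B\to\Sigma$ at a site $u$ is $\Phi((\omega(gu))_{g\in S})$. Let $\val(\Phi)$ be the supremum of the average score over all grids and labelings. Note that the product of two grids is a grid, and that pulling a labeling back to the product preserves its average score.

\begin{proof}[Proof of Theorem~\ref{thm:template}]
Lemma~\ref{lem:single} below gives a rule whose value is not computable, and Lemma~\ref{lem:encode} turns it into complexes as required, for one value of $p$. To pass from $p$ to $p+1$, allow the new element to be added to every face. This does not change $d(\cA,\cB)$, and creates no face of size $p$.
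\end{proof}

We first put rules into a normal form. Suppose that a set of \emph{allowed} pairs of symbols is given for each generator. A labeling $\omega$ has a \emph{violation} at $u$ if $(\omega(u),\omega(gu))$ is not allowed for some generator $g$.

\begin{lemma}\label{lem:normal}
From a rule $\Phi$ one can compute an alphabet $\Sigma$ with allowed pairs, weights $w:\Sigma\to\{0,\dots,W\}$, an integer $C$, and rationals $a>0$ and $a'$ such that the following hold for $v:=a\val(\Phi)+a'$.
\begin{itemize}
\item[(i)] The supremum of the average weight over labelings without violations is $v$.
\item[(ii)] A labeling with violations at a $\phi$ fraction of the sites has average weight at most $v+C\phi$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $S$ is the ball of some radius $R$ in the word metric. The new symbols are the functions from $S$ to the old alphabet, weighted by $a\Phi+a'$ for suitable $a,a'$. Allow $(s,s')$ for the generator $g$ if $s'(h)=s(hg)$ whenever $h,hg\in S$. An old labeling $\omega$ gives the new labeling $u\mapsto(\omega(hu))_{h\in S}$, which has no violations. Conversely, given a new labeling $\omega'$, put $\omega(u)=\omega'(u)(1)$. If there is no violation within distance $R$ of $u$, then $\omega'(u)(h)=\omega(hu)$ for all $h\in S$, as we see by removing the letters of $h$ from the right. Both statements follow, with $C=W|S|$.
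\end{proof}

\subsection{From rules to templates}

\begin{lemma}\label{lem:encode}
For every rule $\Phi$, there are $p$ and complexes $\cA,\cB$ on $[p]$ with no face of size $p-1$ such that $d(\cA,\cB)=a\val(\Phi)+a'\ge8/9$ for some rationals $a>0$ and $a'$.
\end{lemma}
\begin{proof}
We work with the normal form of Lemma~\ref{lem:normal}. A template carries only one bit per site, so we encode each symbol by a square block from which any row or column can read it.

Choose distinct odd integers $m_s\ge3$ for $s\in\Sigma$. Let $q_s=10m_s$ and $Z=\prod_s\Z_{q_s}$, and let
\[
C_s:=\{z\in Z:z_s\notin\{0,1,\dots,m_s-2,m_s\}\}.
\]
Each $C_s$ has density $9/10$. We identify sets with their indicator vectors.

\begin{claim}\label{cl:rigid}
If every row and every column of a $Z\times Z$ matrix is a translate of some $C_s$, then all of them have the same symbol $s$.
\end{claim}
\begin{poc}
For odd $m$ and $|\zeta|=1$, we have
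\[
(1-\zeta)(1+\zeta+\dots+\zeta^{m-2}+\zeta^m)=1-\zeta^{m-1}+\zeta^m-\zeta^{m+1}.
\]
Four unit complex numbers sum to zero only if they form two opposite pairs. Here this means $\zeta=1$ or $\zeta^2=\zeta^m=-1$, and the latter is impossible. So $C_s$, as a function of $z_s$, has no zero Fourier coefficient, and its $q_s$ translates are linearly independent.

Let $I$ and $J$ be the sets of row symbols and column symbols. The rows with symbol $s$ sum to a function of the coordinate $z_s$. All column sums are equal, so each of these functions is constant. By linear independence, all translates of $C_s$ occur equally often as rows. Thus there are $\sum_{s\in I}q_s$ distinct rows and $\prod_{s\in I}q_s$ distinct columns. By symmetry,
\[
\sum_{s\in J}q_s=\prod_{s\in I}q_s\ge\sum_{s\in I}q_s=\prod_{s\in J}q_s\ge\sum_{s\in J}q_s .
\]
Equality forces $|I|=|J|=1$, and then $I=J$.
\end{poc}

Let $N$ be large, $\Gamma=Z\times\Z_N$ and $g=|\Gamma|$. In this proof, implied constants do not depend on $N$. Obtain $D_s$ from $C_s\times\Z_N$ by deleting any $W-w(s)$ points, so that
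\begin{equation}\label{eq:size}
|D_s|/g=9/10-(W-w(s))/g .
\end{equation}

\begin{claim}\label{cl:robust}
Suppose that each line (row or column) of a set $M\subseteq\Gamma\times\Gamma$ is assigned a symbol $s$ and is contained in a translate of $D_s$. Its \emph{deficiency} is $|D_s|$ minus its size. Then the number of positions whose row and column have different symbols is at most a constant times the total deficiency.
\end{claim}
\begin{poc}
Extend every row of $M$ to a translate of the corresponding $C_s\times\Z_N$ to obtain a set $R$, and every column to obtain a set $K$. Call a row \emph{bad} if it has at least $N/(4|Z|)$ points in $R\setminus K$, and a column bad if it has this many in $K\setminus R$. As $M\subseteq R\cap K$, a bad line has deficiency at least $N/(4|Z|)-W=\Omega(N)$. So we are done if there are at least $N$ bad lines, and we assume otherwise.

Extend any good row to a set of good rows, one from each coset $\{z\}\times\Z_N$. Choose one column from each coset uniformly at random. With probability at least $3/4$, the resulting $Z\times Z$ submatrix has no point of $R\setminus K$. In this case $R$ and $K$ agree on it, since both have density $9/10$ there, and Claim~\ref{cl:rigid} applies. Hence every good row has the same symbol as at least $3/4$ of all columns. So the good rows share one symbol, and by symmetry so do the good columns. Most columns are good, so the two symbols coincide. Thus every mismatch lies on a bad line, and the claim follows.
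\end{poc}

We take $\{0,\dots,k\}\times\Gamma$ as the ground set, so $p=(k+1)g$. The faces of $\cA$ are the subsets of the sets
\begin{equation}\label{eq:face}
\bigcup_{i=0}^k\{i\}\times(D_{s_i}+z_i),
\end{equation}
where $z_i\in\Gamma$ and $(s_0,s_i)$ is allowed for $\sigma_i$ for every $i\in[k]$. Define $\cB$ likewise, using the $\tau_i$. There are no faces of size $p-1$. We show that $d(\cA,\cB)=9/10-(W-v)/g$, which proves the lemma.

Let $\omega$ be a labeling of a grid $A\times B$ without violations, and let $\sigma_0,\tau_0$ be identities. Define $\sigma_{i,z}(a,x)=(\sigma_ia,x+z)$ on $A\times\Gamma$, and $\tau_{i,z}$ on $B\times\Gamma$ similarly. The pairs $((a,x),(b,y))$ with $x+y\in D_{\omega(a,b)}$ form a template. By \eqref{eq:size}, this proves the lower bound.

Conversely, let $(A,B,E)$ be a template of density $d$, with permutations $\sigma_{i,z},\tau_{i,z}$. For each $u\in A\times B$, choose a set \eqref{eq:face} containing $\{(i,z):\sigma_{i,z}u\in E\}$, and call its symbols $s_i(u)$. Define $s'_j(u)$ from $\cB$ likewise. The numbers $\E_u|D_{s_i(u)}|/g-d$ and $\E_u|D_{s'_j(u)}|/g-d$ are nonnegative. Let $\Delta$ be the largest of them.

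For each $u,i,j$, apply Claim~\ref{cl:robust} to $M=\{(x,y):\sigma_{i,x}\tau_{j,y}u\in E\}$. Its column $y$ has symbol $s_i(\tau_{j,y}u)$ and its row $x$ has symbol $s'_j(\sigma_{i,x}u)$. The total deficiency, averaged over $u$, is at most $2g^2\Delta$. So we can fix $x,y$ such that, for all but an $O(\Delta)$ fraction of $u$, these two symbols agree for all $i,j$. Write $\sigma_i=\sigma_{i,x}$ and $\tau_j=\tau_{j,y}$. Changing variables for each $i,j$, we see that for all but an $O(\Delta)$ fraction of $u$, all the symbols
\[
s_i(\sigma_i^{-1}u),\quad s'_j(\tau_j^{-1}u)\qquad(0\le i,j\le k)
\]
are equal to $\omega(u):=s_0(\sigma_0^{-1}u)$. On the grid with generators $\sigma_i\sigma_0^{-1}$ and $\tau_j\tau_0^{-1}$, the labeling $\omega$ therefore has violations at an $O(\Delta)$ fraction of the sites. By Lemma~\ref{lem:normal}(ii), the average weight of $\omega$, and hence that of each $s_i$ and $s'_j$, is at most $v+O(\Delta)$. Now \eqref{eq:size} gives
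\[
d+\Delta\le9/10-(W-v)/g+O(\Delta)/g,
\]
which proves the upper bound when $N$ is large.
\end{proof}

\subsection{From games to rules}

Call a rule on $2$-grids \emph{small} if it reads only the sites $u,\sigma_1u,\sigma_2u,\tau_1u,\tau_2u$, takes values in $\{-2,0,1\}$, and has nonnegative value. The next proof uses the known link between games and the group algebra of $F_2\times F_2$ (see~\cite{FNT}), and a spherical version of the classical Gaussian construction of actions from unitary representations.

\begin{lemma}\label{lem:small}
From a Turing machine $e$, one can compute a small rule $\Psi_e$ and rationals $c_e<c'_e$ such that $\val(\Psi_e)\ge c'_e$ if $e$ halts, and $\val(\Psi_e)\le c_e$ otherwise.
\end{lemma}
\begin{proof}
Take the game from Theorem~\ref{thm:mip}. Let $\zeta=e^{2\pi i/m}$ and $\varphi(z)=m^{-2}\sum_{|j|<m}(m-|j|)z^j$. On the unit circle, $\varphi(z)=|\frac1m\sum_{j=0}^{m-1}z^j|^2$ and $\sum_{a\in\Z_m}\varphi(\zeta^{-a}z)=1$. So $(\varphi(\zeta^{-a}U))_a$ is a measurement for every unitary $U$. Every projective measurement $(P_a)$ arises in this way, from $U=\sum_a\zeta^aP_a$. Taking $0\le x,y<q$, define
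\[
M:=\sum_{x,y,a,b}c_{xyab}\,\varphi(\zeta^{-a}\sigma_1^x\sigma_2\sigma_1^{-x})\,\varphi(\zeta^{-b}\tau_1^y\tau_2\tau_1^{-y})\in\C[F_2\times F_2].
\]
It acts on functions $f$ on a grid through $(gf)(u)=f(g^{-1}u)$. Choose a rational $\eta>0$ that is small in terms of the sum of the absolute values of the coefficients of $M$. Let $\Phi$ be a rule with alphabet $\{z\in\eta\Z[i]:|z|\le2/\eta\}$ such that the score of a labeling $f$ at $u$ is within $1/10$ of
\begin{equation}\label{eq:score}
\operatorname{Re}\big((Mf)(u)\overline{f(u)}\big)-\tfrac12|f(u)|^2 .
\end{equation}
If $e$ does not halt, then the average of \eqref{eq:score} is at most $0$, since $\C^{A\times B}=\C^A\otimes\C^B$. So $\val(\Phi)\le1/10$.

Suppose that $e$ halts. Take projective measurements achieving at least $0.95$, and let $U_x$ be the unitaries corresponding to the first player. On the direct sum of $q$ copies of the first space, let $\sigma_1$ shift copy $x$ to copy $x-1$ cyclically, and let $\sigma_2=\bigoplus_xU_x$. Then $\sigma_1^x\sigma_2\sigma_1^{-x}$ acts as $U_x$ on copy $0$. Doing the same for the second player, we get unitary representations $\cH,\cH'$ of $F_2$ and a unit vector $\psi\in\cH\otimes\cH'$ with $\langle M\psi,\psi\rangle\ge0.95$.

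Let $\bm x,\bm y$ be independent and uniform on the spheres of radii $\sqrt{\dim\cH}$ and $\sqrt{\dim\cH'}$ in these spaces, and let $f(\bm x,\bm y)=\langle\psi,\bm x\otimes\bm y\rangle$. The map $\psi\mapsto f$ is a linear isometry which commutes with the action of $F_2\times F_2$. So the mean of \eqref{eq:score} is at least $0.45$. Write $\psi=\sum_j\bm e_j\otimes\bm v_j$ with $(\bm e_j)$ orthonormal. Using the standard bound $\E|\langle\bm v,\bm x\rangle|^4\le2|\bm v|^4$ on both spheres and Minkowski's inequality, we get
\[
\E|f|^4\le2\,\E\Big(\sum_j|\langle\bm v_j,\bm y\rangle|^2\Big)^2\le4 .
\]

Partition each sphere into pieces of equal measure and arbitrarily small diameter (see~\cite{FS}). A generator $g$ preserves measure, so by Hall's theorem there is a permutation which sends each piece $D$ to a piece meeting $gD$. Picking one point from each piece, we obtain a grid. By uniform continuity, we may assume that on this grid \eqref{eq:score} has mean at least $0.44$ and $\E|f|^4\le5$. Round the values of $f$ of modulus at most $1/\eta$ to the alphabet, and replace the others by $0$. This changes $f$ by at most $3\eta$ in $L^2$-norm, so the mean of \eqref{eq:score} stays above $0.4$. Hence $\val(\Phi)\ge3/10$.

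It remains to make the rule small. Apply Lemma~\ref{lem:normal} to $\Phi$, and take an integer $Q>\max\{C,W\}$. Add to each label a counter $c(u)\in\{0,\dots,Q-1\}$, and let $w(u)$ be the weight at $u$. Define the score of $\Psi_e$ at $u$ to be
\[
\big(w(u)+c(u)-c(\sigma_1u)\big)/Q
\]
if this is an integer and there is no violation at $u$, and $-2$ otherwise. The displayed number lies in $(-1,2)$, and the counters cancel on average. So if a $\phi$ fraction of the sites have violations, the average score is at most $(v+C\phi)/Q-\phi\le v/Q$. Conversely, take a labeling without violations, and multiply its grid by one in which $\sigma_1$ is a cycle of length $Q|A|!$. The total weight of each $\sigma_1$-cycle is then divisible by $Q$, so the counters can be chosen to avoid the score $-2$. Thus $\val(\Psi_e)=v/Q\ge0$, and the lemma follows.
\end{proof}

\subsection{A single rule for all machines}

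We now run the rules $\Psi_e$ side by side. Running Turing machines at all scales of a tiling goes back to Berger and Robinson (see~\cite{Robinson}), and Watson and Cubitt~\cite{WC} used it to write their outputs into an energy density. Our additional generators make the effect of tiling errors easy to bound.

\begin{lemma}\label{lem:single}
There is a rule whose value is not computable.
\end{lemma}
\begin{proof}
For $n\ge1$, define a small rule $\Theta_n$ with alphabet $\{0,1\}^n$ as follows. Let $2^e$ be the largest power of $2$ dividing $n$, and run the algorithm that prints the table of $\Psi_e$ for $n$ steps. If it finishes, read each word as a symbol of $\Psi_e$ by reducing it modulo the size of the alphabet, and apply $\Psi_e$. Otherwise let $\Theta_n=0$. Put $v_n=\val(\Theta_n)\in[0,1]$. Given $e$, we can find $n$ with $v_n=\val(\Psi_e)$. So by Lemma~\ref{lem:small}, no algorithm approximates all the $v_n$.

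We construct a rule $\Phi$ and an integer $r\ge2$ with
\begin{equation}\label{eq:sum}
\val(\Phi)=\sum_{n\ge1}r^{-n}v_n .
\end{equation}
This suffices. Indeed, enumerating labeled grids gives lower bounds converging to each $v_n$. If the sum were computable, then subtracting lower bounds for all the other terms would give upper bounds converging to $v_n$ as well.

\smallskip\noindent\emph{The tiles.}
The function $\Theta_n$ is computable in linear space. So it is computed by a fixed one-tape machine which stays on its $n$ input cells and has a run of length at most $c^n$, for some integer $c\ge2$. We use Wang tiles with a distinguished \emph{border} color. A \emph{box} is a correctly tiled rectangle in which exactly the outer sides have the border color. In a box of height $n$, the \emph{vertical tape} is the left column, and the \emph{horizontal tape} consists of the first $n$ tiles of the bottom row. An \emph{anchor} is a tile whose left and bottom sides are borders. The standard simulation of machines by tiles gives a finite tile set with the following properties.
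\begin{itemize}
\item[(T1)] Tiles that match along a non-border side agree on which of the two sides perpendicular to it are borders. Tiles may be marked as lying on either tape, and as being first or last on it. Tape tiles carry five bits. The tiles marked first are exactly the anchors, and each anchor shows a number in $\{-2,0,1\}$.
\item[(T2)] Every box of height $n$ has width at least $n$ and is correctly marked. Both tapes spell the same five words $w_0,\dots,w_4\in\{0,1\}^n$, and the anchor shows $\Theta_n(w_0,\dots,w_4)$.
\item[(T3)] Any five words of length $n$ occur in a box of width at most $c^n$.
\end{itemize}
Concretely, the columns are the successive configurations of the machine, which must have halted by the right border, and the output is sent back along the bottom row. In a second layer, a diagonal signal from the anchor locates the $n$-th column, and reflects the bits of the left column down to the bottom row.

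\smallskip\noindent\emph{The rule.}
Let $r=4c$. We use generators $\alpha,\sigma_1,\sigma_2,\gamma$ and $\gamma_i$ ($i\in\Z_r$) on $A$, and $\beta,\tau_1,\tau_2$ on $B$, padded with unused ones. We think of $\alpha$ as a step to the right and of $\beta$ as a step up. A label consists of a tile or a blank, and a \emph{type} in $\Z_r$. A site $u$ carrying a tile is \emph{faulty} if one of the following fails.
\begin{itemize}
\item[(F1)] If the right side of $u$ is not a border, then $\alpha u$ carries a matching tile. The same holds for the top side and $\beta u$.
\item[(F2)] If $u$ is on a vertical tape, then so is $\sigma_iu$ for $i=1,2$, with the same first and last marks, and the $w_0$-bit of $\sigma_iu$ is the $w_i$-bit of $u$. The same holds for horizontal tapes, with $\tau_i$ and $w_{2+i}$.
\item[(F3)] If $u$ is on a vertical tape and is not last, then every $\gamma_iu$ is on a vertical tape. It is first if and only if $u$ is first, in which case it has type $i$. It is last if and only if $\beta u$ is last.
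\item[(F4)] If $u$ is both first and last on a vertical tape, then none of $\gamma u,\dots,\gamma^{r-1}u$ is.
\end{itemize}
The score of $\Phi$ at $u$ is the number shown there (zero if $u$ is not an anchor), minus $100$ if $u$ is faulty.

\begin{claim}\label{cl:upper}
$\val(\Phi)\le\sum_nr^{-n}v_n$.
\end{claim}
\begin{poc}
Consider a labeling with $f$ faulty sites. From a site, walk down through tiles until the bottom side is a border, and then left until the left side is a border. If this ends at an anchor, we say that the anchor \emph{owns} the site. An anchor is \emph{bad} if it owns a faulty site, so there are at most $f$ bad anchors.

Any other anchor is the corner of a box whose sites it owns. Indeed, walk right from it, and then up from each site reached, until meeting a border. By induction, (T1) and (F1) show that each site visited is owned by the anchor and matches its neighbors. The walks stop, since they cannot re-enter their starting sites across a border. By (T1), all the columns have the same height.

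Let $U_n$ be the set of anchors that are not bad and have a box of height $n$. By (F4), $r|U_1|\le|A||B|$. Let $n\ge2$ and $u\in U_n$. As $\gamma_i$ commutes with $\beta$, (F3) shows that $\gamma_iu$ is an anchor of type $i$ which is bad or lies in $U_{n-1}$. The map $(u,i)\mapsto\gamma_iu$ is therefore injective. So $r|U_n|\le|U_{n-1}|+f_n$ for some $f_n\ge0$ with $\sum_nf_n\le f$. Iterating this and using $0\le v_n\le1$, we obtain
\begin{equation}\label{eq:count}
\sum_nv_n|U_n|\le|A||B|\sum_nr^{-n}v_n+f .
\end{equation}

Call $\sigma_1u,\sigma_2u,\tau_1u,\tau_2u$ the \emph{neighbors} of $u$. By (F2), each neighbor of $u\in U_n$ is a bad anchor or lies in $U_n$. In the latter case, its word $w_0$ is the corresponding word among $w_1,\dots,w_4$ of $u$. Let $\partial_n$ be the set of $u\in U_n$ with a bad neighbor, so that $\sum_n|\partial_n|\le4f$.

Keep only the generators $\sigma_i,\tau_i$, and multiply our grid by a nearly optimal labeled grid for $\Theta_n$. Label $(u,u')$ by the word $w_0$ of $u$ if $u\in U_n$, and by the label of $u'$ otherwise. The $\Theta_n$-score at $(u,u')$ is the number shown at $u$ if $u\in U_n\setminus\partial_n$. It is the score at $u'$ if $u$ and its neighbors lie outside $U_n$. A permutation enters $U_n$ as often as it leaves it, so at most $5|\partial_n|$ sites $u$ are of neither kind. The average score on the product is at most $v_n$, and any two scores differ by at most $3$. Hence the numbers shown on $U_n$ sum to at most $v_n|U_n|+15|\partial_n|$. By \eqref{eq:count}, the numbers shown on all anchors sum to at most $|A||B|\sum_nr^{-n}v_n+62f$, which proves the claim.
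\end{poc}

\begin{claim}\label{cl:lower}
$\val(\Phi)\ge\sum_{n\le N}r^{-n}v_n$ for every $N$.
\end{claim}
\begin{poc}
We first lay out the boxes. Let $|A|=r^N$ and $B=\Z_{2^N}$, with $\beta y=y+1$. For $n\in[N]$, $h\in\Z_{2^{n-1}}$ and $\bm s\in\Z_r^{N-n}$, choose an element $a(n,h,\bm s)\in A$ and a path of $c^n$ elements starting there. These paths can be disjoint, since $\sum_n2^{n-1}c^nr^{N-n}\le r^N$. Let $\alpha$ follow the paths. Reserve a rectangle of height $n$ and width $c^n$ with corner $(a(n,h,\bm s),y)$ for every $y\equiv h\pmod{2^{n-1}}$. The rectangles are disjoint, and the corners of those of height $n$ have density exactly $r^{-n}$.

For $n\ge2$, let
\[
\gamma_i\,a(n,h,\bm s):=a\big(n-1,\ h\bmod2^{n-2},\ (\bm s,\,i+h')\big),
\]
where $h'$ is the binary digit of $h$ of weight $2^{n-2}$. This map is injective, so it extends to a permutation of $A$. For $n<N$, let the type of the corner $(a(n,h,\bm s),y)$ be the last entry of $\bm s$ minus the digit of $y$ of weight $2^{n-1}$. Then $\gamma_i$ sends corners of height $n\ge2$ to corners of height $n-1$ and type $i$. Let $\gamma$ consist of cycles of length $r$, each containing one element $a(1,0,\bm s)$. Let $\sigma_i,\tau_i$ act trivially on this layout.

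Multiply the layout by nearly optimal labeled grids for $\Theta_1,\dots,\Theta_N$, on which all generators other than $\sigma_i,\tau_i$ act trivially. At each corner of height $n$, use (T3) to place a box spelling the five words read by $\Theta_n$ in the $n$-th factor. Leave all other sites blank. No site is faulty, and the average score is arbitrarily close to $\sum_{n\le N}r^{-n}v_n$.
\end{poc}

Claims~\ref{cl:upper} and~\ref{cl:lower} give \eqref{eq:sum}, completing the proof.
\end{proof}

\end{document}
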